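\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\opt}{\Delta^*}
\newcommand{\hV}{\widehat V}
\newcommand{\hR}{\widehat R}
\newcommand{\hC}{\widehat C}
\newcommand{\room}{\mathrm{room}}

\begin{document}
\title{Optimal Approximation of Minimum Degree Steiner Trees\\ in Parallel and in Almost-linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a graph with $n$ vertices, $m$ edges and a set of terminals, the minimum degree Steiner tree problem asks for a tree that contains the terminals and has the smallest possible maximum degree $\opt$. Degree $\opt+1$, which is best possible unless $\mathrm{P}=\mathrm{NP}$, can be reached by a sequential local search in $\tilde O(mn)$ time [F\"urer \& Raghavachari 1994]. We show that the same guarantee follows from polylogarithmically many minimum cost flow computations, with near-linear additional work and polylogarithmic depth. Consequently, finding a Steiner tree of degree at most $\opt+1$ is in RNC, and it is NC-equivalent to bipartite perfect matching. Even for spanning trees, the best published guarantee we know of in polylogarithmic depth is $O(\opt\log n)$. The reduction also gives a deterministic $m^{1+o(1)}$ time algorithm for Steiner trees of degree at most $\opt+1$.
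\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices and $m$ edges, and let $Z\subseteq V$ be a set of terminals. A Steiner tree is a subtree of $G$ that contains $Z$, and $\opt$ denotes the smallest maximum degree of such a tree. The case $Z=V$ is the minimum degree spanning tree problem, which includes the Hamiltonian path problem. F\"urer and Raghavachari~\cite{FR94} showed how to find a Steiner tree of degree at most $\opt+1$ in $\tilde O(mn)$ time.\footnote{The notation $\tilde O$ suppresses factors polylogarithmic in $n$.} Their algorithm makes a long sequence of improvements, each depending on the previous ones. Later algorithms for spanning trees, starting with that of Duan, He and Zhang~\cite{DHZ}, make many improvements at a time. They either relax the degree guarantee or stay a polynomial factor away from linear time.

\subsection{Our results}
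We show that polylogarithmically many rounds of improvement suffice for the optimal guarantee, for every set of terminals. By a \emph{flow call} we mean the computation of an integral minimum cost maximum flow in a network with $O(n)$ nodes, $\tilde O(m)$ arcs, and polynomially bounded nonnegative integer capacities and costs.

\begin{theorem}\label{main}
There is a deterministic algorithm that, given $G$, $Z$ and integer bounds $b(v)\ge2$, either finds a Steiner tree in which every vertex $v$ has degree at most $b(v)+1$, or correctly reports that no Steiner tree obeys the bounds $b(v)$. It makes $O(\log^{10}n)$ flow calls, and otherwise uses $\tilde O(m)$ work and polylogarithmic depth.
\end{theorem}

The first consequence identifies the parallel complexity of the problem.

\begin{theorem}\label{parallel}
A Steiner tree of degree at most $\opt+1$ can be found in RNC. Moreover, this task is equivalent under deterministic NC Turing reductions to finding a perfect matching in a bipartite graph. Both statements also hold for spanning trees.
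\end{theorem}

Thus every derandomization of bipartite matching carries over. For example, the task is in quasi-NC by~\cite{FGT}. The second consequence concerns sequential time.

\begin{theorem}\label{fast}
A Steiner tree of degree at most $\opt+1$ can be found deterministically in $m^{1+o(1)}$ time, and with high probability in $\tilde O(m+n^{1.5})$ time.
\end{theorem}

The parallel algorithm uses polynomial work, and we do not obtain $\tilde O(m)$ time on sparse graphs. In both cases the flow calls are the only obstacle.

Our algorithm keeps a forest that already obeys the bounds $b+1$ and reduces its number of components. A component is attached to some vertex. If that vertex has no room, it sheds a subtree, which is attached elsewhere, and so on. Such sequences resemble flow paths, with one complication. Each new edge also needs room at its end inside the moving subtree, and this room is made by rearranging the subtree. Another sequence passing through the subtree can ruin the rearrangement. With Steiner vertices, different rearrangements also compete for the vertices outside the forest.

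Three observations resolve these conflicts. First, it suffices to move subtrees rooted at light children, and these nest only $O(\log n)$ deep. Second, a sequence that disturbs a subtree could have ended inside it. We therefore give every subtree a sink of fictitious capacity $\Theta(\log^2n)$. A minimum cost flow passes by a sink only if the sink is full, and few sinks are full. The price is polylogarithmic congestion, which a second flow removes. The optimality of the second flow ensures that no cycle is created. Third, the vertices outside the forest can be divided in advance, so that each subtree either has its neighbourhood to itself or has an immediate way to end its sequence.

\subsection{Related work}
For spanning trees, the algorithm of~\cite{DHZ} finds degree $(1+\epsilon)\opt+O(\epsilon^{-2}\log n)$ in $\tilde O(m/\epsilon^7)$ time. Chekuri, Quanrud and Torres~\cite{CQT} gave fast algorithms based on the linear programming relaxation. Bhattacharya, Farokhnejad and Wang~\cite{BFW} reached $\opt+1$ in $\tilde O(mn^{3/4})$ time. Together with Saranurak~\cite{BFSW}, they improved this to $\tilde O(mn^{2/3})$ and obtained degree $\lceil(1+\epsilon)\opt\rceil+1$ in $\tilde O(m/\epsilon^2)$ time. For Steiner trees of degree $\opt+1$ we know of no published improvement on~\cite{FR94}.

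In the parallel setting, F\"urer and Raghavachari~\cite{FR90} gave an NC algorithm for spanning trees of degree $O(\opt\log n)$. Dinitz, Halld\'orsson, Izumi and Newport~\cite{DHIN} obtained degree $O(\opt+\log n)$ in the distributed setting. For spanning trees with edge costs, Singh and Lau~\cite{SL} achieved additive error one at optimal cost by solving a sequence of linear programs.

Several ingredients below come from earlier work. Reducible vertices, their recursive unblocking (Lemma~\ref{free}) and the counting behind Lemma~\ref{value} are adapted from~\cite{FR94}. Measuring progress by the number of components of a degree-bounded forest, and moving pendant subtrees, follow~\cite{BFW}. Heavy and light children are from~\cite{ST}. Separating many sets with one flow per bit of their names is an idea from the isolating cuts method~\cite{LP}.

\section{Preliminary}
Assume $|Z|\ge2$, and let $\lambda=\lfloor\log_2n\rfloor+1$. Vertices have distinct $\lambda$-bit names. A forest $F\subseteq G$ is \emph{valid} if it contains $Z$, each of its vertices of degree at most one is a terminal, and $\deg(v)\le b(v)+1$ for all $v$. Here $\deg$ is the degree in $F$. A vertex of $F$ is \emph{saturated} if $\deg(v)=b(v)+1$. We write $f$ for the number of components of $F$.

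Root each component arbitrarily. Let $p(v)$ be the parent of $v$, and let $D(v)$ be the set of descendants of $v$, including $v$. Among the children of a vertex, one with the most descendants is \emph{heavy} and the others are \emph{light}. A \emph{branch} is a root or a light child. For branches we write $u'\le u$ if $D(u')\subseteq D(u)$, and we call them \emph{disjoint} if $D(u')\cap D(u)=\emptyset$. Any two branches are comparable or disjoint.

The \emph{level} of a branch $u$ is $\lfloor\log_2|D(u)|\rfloor$. If $u'<u$, then $u'$ has a smaller level. So distinct branches of equal level are disjoint, and each vertex lies in $D(u)$ for at most $\lambda$ branches $u$. Following heavy children from $u$ leads to a childless vertex $\ell(u)$. It is an unsaturated terminal, and it lies in no $D(u')$ with $u'<u$.

\subsection{Reducible vertices and cores}
Throughout this subsection $H$ is an arbitrary graph on $V(F)$. For spanning trees it will be $G$ itself.

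\begin{defn}[reducible vertices]
For branches $u$ in order of increasing level, let $R(u)$ be the smallest subset of $D(u)$ that contains the unsaturated vertices of $D(u)$ and satisfies
\begin{equation}\tag{$*$}
u'<u\text{ and an edge of $H$ joins $R(u')$ to $R(u)\setminus D(u')$}\quad\Longrightarrow\quad p(u')\in R(u).
\end{equation}
A branch $u'<u$ is \emph{open in $u$} if $p(u')\notin R(u)$. The \emph{body} $B(u)$ is obtained from $D(u)$ by removing $D(u')$ for all $u'$ open in $u$. The \emph{core} is $C(u)=B(u)\cap R(u)$.
\end{defn}

The body induces a subtree of $F$ containing $u$, and the core contains $\ell(u)$.

\begin{lemma}\label{struct}
\begin{enumerate}[(a)]
\item If $u'<u$, then $R(u')\subseteq R(u)$.
\item If $u'$ is open in $u$, then $R(u)\cap D(u')=R(u')$. Hence a branch below $u'$ is open in $u'$ if and only if it is open in $u$.
\item The bodies of $u$ and of the branches open in $u$ partition $D(u)$. Their cores partition $R(u)$, and no edge of $H$ joins two of these cores.
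\end{enumerate}
\end{lemma}
\begin{proof}
(a) The set $R(u)\cap D(u')$ contains the unsaturated vertices of $D(u')$ and satisfies $(*)$ for $u'$.

(b) Let $A=R(u')\cup(R(u)\setminus D(u'))$, a subset of $R(u)$. It suffices to show that $A$ satisfies $(*)$ for $u$. Suppose that $u''<u$ and an edge joins $R(u'')$ to $z\in A\setminus D(u'')$. Then $p(u'')\in R(u)$, and we are done unless $p(u'')\in D(u')$. In that case $u''<u'$, so $R(u'')\subseteq R(u')$. As $u'$ is open, $z\notin R(u)\setminus D(u')$. Thus $z\in R(u')$, and $(*)$ for $u'$ gives $p(u'')\in R(u')$.

(c) Assign each vertex of $D(u)$ to the smallest of these branches that contains it. By (b), this gives both partitions. Given two of the branches, name them $u_1,u_2$ so that $u_2\not\le u_1$. Then $u_1$ is open in $u$ and $C(u_2)\subseteq R(u)\setminus D(u_1)$, so $(*)$ excludes an edge between the cores.
\end{proof}

Consider the digraph on $D(u)$ that has an arc $p(u')\to z$ whenever $u'<u$, $z\in D(u)\setminus D(u')$, and an edge of $H$ joins $R(u')$ to $z$. Then $R(u)$ is the set of vertices that can reach an unsaturated vertex in this digraph.

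For a vertex $x$ in some $R(u)$, let $\mu(x)$ be the smallest such branch $u$. By Lemma~\ref{struct}(a), $x\in R(u)$ if and only if $\mu(x)\le u$. The \emph{stamp} $\tau(x)$ is the pair consisting of the level of $\mu(x)$ and the distance from $x$ to the unsaturated vertices in the digraph of $\mu(x)$. Stamps are compared lexicographically. If $x$ is saturated, the first arc of a shortest path gives a light child $u'$ of $x$ and an edge $yz$ of $H$ with
\begin{equation}\label{step}
y\in R(u'),\qquad z\in R(\mu(x))\setminus D(u'),\qquad \tau(y),\tau(z)<\tau(x).
\end{equation}

\begin{lemma}[freeing a vertex]\label{free}
Let $x\in C(u)$. One can exchange some edges of $F[B(u)]$ for a matching of $H$ with all ends in $C(u)\setminus\{x\}$, so that $B(u)$ is still spanned by a tree, all degrees remain at most $b+1$, and $x$ has degree at most $b(x)$.
\end{lemma}
\begin{proof}
For each saturated $w\in C(u)$, consider the edges $yz$ of $H[C(u)]$ whose path in $F$ has $w$ as an interior vertex. Let $e(w)$ be one that minimizes $\max\{\tau(y),\tau(z)\}$. The edge given by \eqref{step} for $w$ is a candidate. Indeed, by Lemma~\ref{struct}(c) its ends lie in one core. The corresponding body contains the path between them, hence $w$, so this core is $C(u)$. Therefore $e(w)$ exists, and its ends have smaller stamps than $w$.

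Define a subtree $U(w)$ of $F[B(u)]$ containing $w$ as follows. If $w$ is unsaturated, $U(w)=\{w\}$. Otherwise let $e(w)=yz$, and let $U(w)$ be the union of $U(y)$, $U(z)$ and the path from $y$ to $z$. We prove by induction on $\tau(x)$ that the exchange can be made inside $U(x)$.

If $x$ is unsaturated, nothing is needed. Otherwise let $e(x)=yz$. Every edge used to define $U(y)$ or $U(z)$ has both stamps below $\max\{\tau(y),\tau(z)\}$. So $x$ is not an end of such an edge, and by the choice of $e(x)$ it is not interior to its path. Hence $U(y)$ and $U(z)$ lie in different components of $F-x$. Free $y$ and $z$ by induction, which keeps both components connected. Then add $yz$ and delete the edge from $x$ towards $y$. The added edges form a matching that avoids $x$.
\end{proof}

\begin{lemma}[descent]\label{descent}
Suppose that $\mu(w_0)$ is defined. There is a sequence $w_0,u_1,w_1,\dots,u_k,w_k$ in which the $w_i$ are distinct, $w_k$ is unsaturated, $u_i$ is a light child of $w_{i-1}$, and an edge of $H$ joins $w_i\notin D(u_i)$ to some $x_i\in R(u_i)$. Moreover:
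\begin{enumerate}[(a)]
\item $\mu(w_0)\ge\dots\ge\mu(w_k)$, and $u_i<\mu(w_{i-1})$ for all $i$;
\item if $u<\mu(w_0)$ and $w_k\in R(u)$, then $p(u)\in R(\mu(w_0))$;
\item $w_k\notin R(u_i)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
While $w_{i-1}$ is saturated, choose $(u_i,x_i,w_i)=(u',y,z)$ as in \eqref{step} for $x=w_{i-1}$, with $\tau(z)$ as small as possible. Stamps decrease, and (a) is immediate.

Let $u<\mu(w_0)$ and $w_k\in R(u)$. Let $j\ge1$ be the first index with $w_j\in R(u)$. If $x_j\in D(u)$, then $u_j<u$, because $w_j\in D(u)\setminus D(u_j)$. Rule $(*)$ would then give $w_{j-1}\in R(u)$. So $x_j\in R(u_j)\setminus D(u)$, and applying $(*)$ for $\mu(w_0)$ to the edge $w_jx_j$ proves (b).

If moreover $u=u_i$, then $j>i$, so $u_j<\mu(w_{j-1})\le\mu(w_i)$ and $\tau(x_j)<\tau(w_i)$. The triple $(u_i,w_j,x_j)$ would have been a better choice at $w_{i-1}$. This proves (c).
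\end{proof}

\section{A $\opt+1$ Approximation}
The algorithm starts from the edgeless forest on $Z$ and works in rounds. Each round has three parts.
\begin{itemize}
\item It marks some paths outside $F$. These determine the graph $H$.
\item It computes a first flow. If the value is less than $f-1$, the bounds $b$ are infeasible. Otherwise the flow is used to choose the vertices to which subtrees may be attached.
\item It computes a second flow, and modifies $F$ along all of its paths at once.
\end{itemize}
We first describe the marking, then the modification, and then the first flow. After that we bound the running time, prove the approximation guarantee, and derive the three theorems.

\subsection{Marking Steiner vertices}
A \emph{marking} is a sequence of vertex-disjoint paths in $G-V(F)$. The first vertex of each path is attached, by an edge of $G$, to a vertex of $F$ or of an earlier path. The marked vertices thus form trees hanging from $F$, but they are not part of $F$.

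The \emph{anchor} $a(x)$ of a marked vertex $x$ is the vertex of $F$ from which its tree hangs. For $x\in V(F)$ put $a(x)=x$. For $A\subseteq V(F)$ let $\widehat A=a^{-1}(A)$, and let $\hV$ consist of $V(F)$ and all marked vertices. The graph $H$ has an edge $a(x)a(y)$ for each edge $xy$ of $G[\hV]$ with $a(x)\ne a(y)$. So an edge of $H$ stands for a path of $G$ whose interior vertices are marked and anchored at its ends.

A \emph{region} is a component of $G-\hV$. It \emph{touches} $A$ if it is adjacent to $\widehat A$. Two disjoint subsets of $V(F)$ are \emph{linked} if an edge of $H$ joins them or a region touches both.

\begin{lemma}\label{marking}
With $O(\lambda^2)$ flow calls one can compute a marking and a set of branches, called \emph{isolated}, with the following properties. Here $R$ refers to the final graph $H$.
\begin{enumerate}[(i)]
\item Each marked path has an \emph{owner}, which is a branch $u$ such that the anchor of the path is in $R(u)$. A branch owns at most two paths.
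\item Each non-isolated branch $u$ has a \emph{partner} $u^\dagger$, disjoint from $u$, such that an edge of $H$ joins $R(u)$ to $R(u^\dagger)$. A branch is the partner of at most $\lambda$ branches.
\item If $u,u'$ are disjoint and isolated, no region touches both $R(u)$ and $R(u')$.
\item If $u$ is isolated and $u'$ is open in $u$, then $u'$ is isolated, and $R(u')$ and $R(u)\setminus D(u')$ are not linked.
\end{enumerate}
\end{lemma}
\begin{proof}
When a marking is extended, each newly marked vertex $x$ lies in an old region that touched $\{a(x)\}$. This gives a monotonicity property.
\begin{itemize}
\item[(M)] Two disjoint sets that are touched by a common region after an extension were so before it. Two disjoint sets that are linked after an extension were linked before it.
\end{itemize}

We start with the empty marking and maintain a growing set of \emph{pairs} of disjoint branches. A branch $u$ is isolated unless some pair $\{u_1,u_2\}$ has $u_1\le u$ and $u_2$ disjoint from $u$. In that case one such $u_2$ is its partner. We will pair only isolated branches, so each branch is in at most one pair and is the partner of at most $\lambda$ branches.

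Phase $j=0,\dots,\lambda-1$ defines a set $Q(u)\subseteq D(u)$ for each branch of level $j$. We keep two invariants. Every marked path has its anchor in the set $Q$ of its owner. After phase $j$, property (iii) holds for branches of level at most $j$, with $Q$ in place of $R$. A phase has three steps.

\begin{enumerate}[(1)]
\item Say that a branch $u'$ of level less than $j$ \emph{reaches} $z\in V(F)\setminus D(u')$ if an edge of $H$ joins $Q(u')$ to $z$, or if $u'$ is isolated and a region touches both $Q(u')$ and $\{z\}$. For $u$ of level $j$, initialize $Q(u)$ with the unsaturated vertices of $D(u)$ and all $Q(u')$ with $u'<u$. Close it under the following rule: if $u'<u$ reaches a vertex of $Q(u)$, add $p(u')$. This is a reachability computation. For each added vertex record one witness $(u',z)$, where $z$ is closer to the initial set. A branch occurs in at most one witness over all phases.

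\item We make sure that, for each witness $(u',z)$, an edge of $H$ joins $Q(u')$ to $z$. Only witnesses that use a region need attention. For each of them fix a path in the region from a neighbour of $\widehat Q(u')$ to a neighbour of $\widehat{\{z\}}$. By the second invariant, the branches that use one region form a chain.

Process the witnesses by increasing level of $u'$. Any vertex of the path that is already marked belongs to a path owned by a branch below $u'$, and so lies in $\widehat Q(u')$. Mark the part after the last such vertex, if that part is nonempty, and attach it to this vertex. If there is no such vertex, mark the whole path and attach it to $\widehat Q(u')$. The owner is $u'$.

\item Do the following for each bit position and each bit value in turn. The \emph{sources} are the isolated branches of level $j$ whose names have this value at this position. The \emph{targets} are the isolated branches of level at most $j$ that are disjoint from all sources. Find a maximum family of vertex-disjoint paths in $G-\hV$, each leading from a neighbour of $\widehat Q(u_1)$ for a source $u_1$ to a neighbour of $\widehat Q(u_2)$ for a target $u_2$, with each source and target used at most once. This is one flow call. Mark each path, attach it to $\widehat Q(u_1)$ with owner $u_1$, and create the pair $\{u_1,u_2\}$.
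\end{enumerate}

To check the second invariant, let $u,u'$ be disjoint and still isolated after the phase. By (M) we may assume that $u$ has level $j$. At most one branch of level $j$ contains $u'$, and its name differs from that of $u$. So in some iteration of step (3), $u$ was an unused source and $u'$ an unused target. That iteration changed neither $\widehat Q(u)$ nor $\widehat Q(u')$. By maximality, no region touched both sets afterwards, and by (M) this remains true.

Since $H$ only gains edges, step (2) and induction give $Q(u)\subseteq R(u)$ for all $u$. This proves (i). It also proves (ii), because each pair $\{u_1,u_2\}$ comes with an edge of $H$ between $Q(u_1)$ and $Q(u_2)$.

Finally, we show by induction on the level that $R(u)=Q(u)$ whenever $u$ is isolated at the end. Let $u'<u$ with $p(u')\notin Q(u)$. Suppose that some pair $\{u_1,u_2\}$ has $u_1\le u'$ and $u_2$ disjoint from $u'$. As $u$ is isolated, $u_2<u$. So the pair was created before the phase of $u$, and its edge would have put $p(u')$ into $Q(u)$. Hence $u'$ is isolated throughout, and $R(u')=Q(u')$. By step (1) and (M), the sets $Q(u')$ and $Q(u)\setminus D(u')$ are not linked at the end. Thus $Q(u)$ satisfies $(*)$, so $R(u)=Q(u)$. Properties (iii) and (iv) follow.
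\end{proof}

The marking is fixed for the rest of the round. Properties (iii) and (iv) imply the following.
\begin{itemize}
\item[(S)] Let $u,u'$ be isolated, and suppose that they are disjoint or that $u'$ is open in $u$. Then $C(u)$ and $C(u')$ are disjoint, and no region touches both.
\end{itemize}

\begin{defn}[move]
A \emph{move} of a branch $u$ is a path of $G$ from a vertex of $\hR(u)$ to a vertex of $\hV\setminus\hR(u)$. It must be a single edge, except that if $u$ is isolated it may instead have its interior in a region.
\end{defn}

Put $\room(z)=b(z)+1-\deg(z)$ for $z\in V(F)$, and $\room(z)=b(z)-1$ for marked $z$. In the networks below, $s$ is the source and $t$ is the sink. The node of a branch is distinct from the node of the vertex of the same name. Unless stated otherwise, capacities are unbounded and costs are zero.

\subsection{Forest modification via flows}
A \emph{plan} consists of a set $Y\subseteq\hV$ and a set $\mathcal P$ of marked paths, and is of one of two kinds. In a \emph{direct} plan, $\mathcal P$ is the set of marked paths that meet $Y$. In an \emph{indirect} plan, $\mathcal P=\emptyset$ and $a(Y)\subseteq Y$. A branch $u$ is \emph{safe} if $\hR(u)\cap Y=\emptyset$. Every branch below a safe branch is safe.

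The \emph{network of the plan} has a node for each vertex of $Y$, a node of capacity one for each safe branch, and the following arcs.
\begin{itemize}
\item From $s$ to each safe root, and from each $y\in Y\cap V(F)$ to its safe light children.
\item A \emph{down arc} from each safe $u$ to each maximal branch among those open in $u$.
\item An arc of cost one from a safe $u$ to $y\in Y$, if $u$ has a move from $\hC(u)$ to $y$.
\item An arc of capacity $\room(y)$ from each $y\in Y\cap V(F)$ to $t$.
\item In a direct plan, an arc of capacity $\room(y)$ from each marked $y\in Y$ to $t$.
\item In an indirect plan, arcs $y\to g_{a(y)}\to a(y)$ for each marked $y\in Y$. The \emph{gate} $g_w$ is a node of capacity one, shared by all vertices with anchor $w$.
\end{itemize}
By Lemma~\ref{struct}(b), down arcs lead from a safe $u$ to every branch $u'$ open in $u$. They pass through exactly the branches between $u'$ and $u$ that are open in $u$.

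\begin{lemma}[forest modification]\label{modify}
Given a minimum cost maximum flow of value $q$ in the network of a plan, one can construct a valid forest with at most $f-q+|\mathcal P|$ components.
\end{lemma}
\begin{proof}
Call a branch \emph{used} if its node carries flow, and \emph{lifted} if this flow does not arrive on a down arc. The unit entering a lifted branch $u$ follows zero or more down arcs to a branch $u^*$, and then a move from some $x\in\hC(u^*)$ to some $y\in Y$. Let $h(u)=a(y)$ if it continues through a gate, and $h(u)=y$ otherwise.

Add the paths of $\mathcal P$ to $F$ as new components. Then do the following for all lifted $u$ at once.
\begin{enumerate}[(1)]
\item Delete the edge between $u$ and $p(u)$, unless $u$ is a root.
\item Free $a(x)$ inside $B(u^*)$ by Lemma~\ref{free}, replacing each added edge of $H$ by its path in $G$.
\item Add a path from $a(x)$ to $h(u)$. It follows the marking to $x$, then the move to $y$, and then, if a gate is used, the marking to $a(y)$.
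\end{enumerate}

\emph{The operations do not interfere.}
We claim that if $u'<u$ are both used, then $u'$ is open in $u$. Argue by downward induction on $u'$. If $u'$ is lifted, then $p(u')\in Y$, and the claim holds because $u$ is safe. Otherwise $u'$ is open in a used branch $u''$. If $u''\ge u$, apply Lemma~\ref{struct}(a). If $u''<u$, apply induction and Lemma~\ref{struct}(b).

So used branches have disjoint bodies, and step (1) deletes no edge inside such a body. By (S), each region is used by at most one move. The marked vertices anchored at a vertex of a used core appear in at most one added path, since Lemma~\ref{free} adds a matching that avoids $a(x)$. The anchors of gates and of paths in $\mathcal P$ lie in no used core, by safety, and each gate is used at most once. Hence the paths added in steps (2) and (3) have disjoint interiors, which avoid $F$ and the paths of $\mathcal P$.

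\emph{Degrees.}
These interior vertices have degree two. Vertices of used cores are not in $Y$, and they obey the bound by Lemma~\ref{free}. A vertex $y\in Y\cap V(F)$ gains one edge per entering unit, and loses one per unit sent to a child. So its net gain is at most $\room(y)$. A vertex $y$ on a path of $\mathcal P$ has degree at most $2+\room(y)=b(y)+1$. No other degree increases.

\emph{Cycles.}
Call the components left by step (1) \emph{blocks}, counting the paths of $\mathcal P$ as blocks. Step (2) keeps each block a tree. The block of a lifted $u$ contains $B(u^*)$, because no branch entered by a down arc is lifted. Thus step (3) gives the block of each lifted $u$ one outgoing connection, to the block containing $h(u)$. Exactly $f-q+|\mathcal P|$ blocks have no outgoing connection. It remains to rule out a directed cycle.

Suppose that the blocks of $u_1,\dots,u_k$ form one, where $k\ge1$ and indices are cyclic. So $h_i=h(u_{i-1})$ lies in the block of $u_i$. By safety $h_i\in D(u_i)\setminus R(u_i)$, so $h_i$ is saturated. Therefore some unit leaves $h_i$ to a lifted child $c_i$, which is open in $u_i$.

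For every $i$, cancel the unit that runs from $u_i$ to $h_{i+1}$, and cancel the unit on the arc $h_i\to c_i$. Send a unit along down arcs from $u_i$ to $c_i$ instead. The branches strictly between $u_i$ and $c_i$ lie in the block of $u_i$. So they were unused, or used only by the cancelled unit of $u_i$. The result is a feasible flow of the same value whose cost is smaller by $k$, a contradiction.

We have obtained a forest with $f-q+|\mathcal P|$ components. Replacing each component by its smallest subtree containing the same terminals makes it valid.
\end{proof}

\subsection{Finding a plan}
Let $K=16\lambda^2$. The \emph{search network} has a node for each vertex of $\hV$. For each branch $u$ it has a node of capacity one and cost one, and a further node $t_u$. Its arcs are as follows.
\begin{itemize}
\item From $s$ to each root, and from each vertex of $F$ to its light children.
\item From a branch $u$ to $z$, if $u$ has a move that ends at $z$.
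\item From each $z\in\hV$ to $t$, with capacity $\room(z)$ and cost one.
\item For each branch $v$, from every $z\in\hR(v)$ to $t_v$, and from $t_v$ to $t$ with capacity $K$.
\end{itemize}

Take a minimum cost maximum flow, and let $N$ be its value. Every cycle has positive cost, so the flow splits into $N$ paths, which we call \emph{routes}. Each branch lies on at most one route. A route is \emph{indirect}, with \emph{sink} $v$, if it uses $t_v$, and \emph{direct} if it uses no such node. A branch $v$ is \emph{full} if it is the sink of $K$ routes. At most $N/K$ branches are full.

\begin{lemma}\label{shortcut}
Suppose that a route visits a branch $u$ and incurs further cost after $u$. If $u$ has a move that ends in $\hR(v)$, then $v$ is full.
\end{lemma}
\begin{proof}
Otherwise the rest of the route could be replaced by this move and the arcs through $t_v$, which cost nothing.
\end{proof}

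\begin{lemma}\label{plan}
If $N\ge1$, one can find a plan whose network has a maximum flow value $q$ with $q-|\mathcal P|=\Omega(N/\lambda^7)$.
\end{lemma}
\begin{proof}
Discard every route that visits a full branch, or a non-isolated branch whose partner is full. By Lemma~\ref{marking}(ii), at most $(\lambda+1)N/K\le N/(4\lambda)$ routes are discarded.

Call a vertex on a route \emph{paid} if the route incurs cost after it. Only the last vertex of an indirect route is unpaid. Lemma~\ref{shortcut} gives two facts.
\begin{itemize}
\item[(F1)] If $\hR(v)$ contains a paid vertex, then $v$ is full.
\item[(F2)] On a remaining route, every branch except possibly the last is isolated.
\end{itemize}

We will trace routes in the network of the plan. Consider a move of a safe branch $u$ that ends in $Y$. By Lemma~\ref{struct}(c) it starts in $\hC(u^*)$, where $u^*=u$ or $u^*$ is open in $u$. If $u$ is isolated, then so is $u^*$. So the move can be traced by down arcs to $u^*$, followed by one arc of cost one. In this tracing, a branch node is used only by moves of the at most $\lambda$ branches that contain it.

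\medskip\noindent\emph{Case 1: at least $N/2$ routes are direct.}
At least $N/4$ of them remain. Let $Y$ be the set of their vertices, and take the direct plan. By (F1), all branches on these routes are safe. Tracing each route with weight $1/\lambda$ shows that $q\ge N/(4\lambda)$. By (F1) and Lemma~\ref{marking}(i), each path of $\mathcal P$ has a full owner. Hence $|\mathcal P|\le2N/K\le N/(8\lambda)$.

\medskip\noindent\emph{Case 2: more than $N/2$ routes are indirect.}
Call an indirect route \emph{clean} if no branch strictly below its sink is full. Suppose that there are $r$ minimal full branches. They are the sinks of $Kr$ clean routes. The sink of an unclean route lies strictly above one of them, so at most $(\lambda-1)Kr$ routes are unclean. Therefore at least $N/(2\lambda)$ routes are clean, and at least $N/(4\lambda)$ of these remain. Keep one for each sink. This leaves $M\ge N/(4\lambda K)$ routes.

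We \emph{extend} each kept route to an unsaturated vertex. Let $v$ be its sink. Cut the route at its first vertex $z$ in $\hR(v)$, and append the sequence of Lemma~\ref{descent} for $w_0=a(z)$. Each edge $x_iw_i$ of $H$ in this sequence gives a move of $u_i$ to a vertex with anchor $w_i$. We include that vertex in the extended route. We call $w_k$ the \emph{end} of the route.

All appended branches lie strictly below $v$, so none of them is full. Since the sinks are distinct, each branch occurs at most $\lambda$ times on the extended routes: at most once on an original part, and at most $\lambda-1$ times on appended parts.

We claim that no branch $u$ on an extended route has the end $w_k$ of that route in $R(u)$. For appended branches this is Lemma~\ref{descent}(c). So suppose that $u$ comes before $z$ and $w_k\in R(u)$. Then $u$ is comparable with $\mu(w_0)$. If $u<\mu(w_0)$, Lemma~\ref{descent}(b) gives $p(u)\in R(v)$. But $p(u)$ comes before $z$, contrary to the choice of $z$.

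Hence $u\ge\mu(w_0)$, that is, $z\in\hR(u)$. As $u$ is not full, (F1) shows that $z$ is the last vertex of the original route. It is reached by a move of the last branch $u'$, starting at some $x\in\hR(u')$. Since $z\notin\hR(u')$, we have $u\ne u'$, and $u$ is isolated by (F2). There are two possibilities.
\begin{itemize}
\item If $x\notin\hR(u)$, the reversed move is a move of $u$ that ends in $\hR(u')$. By Lemma~\ref{shortcut}, $u'$ is full, so the route would have been discarded.
\item If $x\in\hR(u)$, then $u$ and $u'$ are comparable, and $u'<u$ because $z\in\hR(u)\setminus\hR(u')$. The vertex $p(u')$ is paid, so $u'$ is open in $u$ by (F1). By Lemma~\ref{struct}(b), $a(z)\in R(u)\setminus D(u')$. The move links this set to $R(u')$, contrary to Lemma~\ref{marking}(iv).
\end{itemize}
This proves the claim.

Say that two extended routes \emph{conflict} if the end of one lies in $R(u)$ for a branch $u$ on the other. Each end causes at most $\lambda^2$ conflicts. So at least $M/2$ routes conflict with at most $4\lambda^2$ others. Select a maximal conflict-free set among these routes. It has $\Omega(M/\lambda^2)$ members.

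Let $Y$ be the set of all vertices on the selected routes, and take the indirect plan. Every branch $u$ on a selected route is safe. Indeed, $u$ is not full, so $\hR(u)$ contains no paid vertex. Any other vertex of $Y$ has as its anchor a vertex $w_i$ of some selected route. If $w_i\in R(u)$, then the end of that route is in $R(u)$ by Lemma~\ref{descent}(a). The claim and the selection exclude this.

Trace the selected routes in the network of the plan, passing from a marked vertex to its anchor through the gate. Each branch node is used at most $\lambda^2$ times. A route with sink $v$ uses gates and arcs into $t$ only at vertices of $R(v)$, and uses each at most once. So these are used at most $\lambda$ times. Every end is unsaturated and has room at least one. Giving each route weight $1/\lambda^2$ shows that $q=\Omega(M/\lambda^4)=\Omega(N/\lambda^7)$.
\end{proof}

\subsection{The main algorithm}
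Algorithm~\ref{alg} puts the parts together.

\begin{algorithm}[ht]
\caption{\textsf{LowDegreeSteiner}$(G,Z,b)$}\label{alg}
$F\leftarrow(Z,\emptyset)$\;
\While{$F$ has $f\ge2$ components}{
 compute the branches, the marking of Lemma~\ref{marking}, and the sets $R(u)$\;
 compute a minimum cost maximum flow in the search network, of value $N$\;
 \If{$N<f-1$}{\Return ``infeasible''\;}
 find a plan by Lemma~\ref{plan}\;
 compute a minimum cost maximum flow in the network of the plan\;
 modify $F$ by Lemma~\ref{modify}\;
}
\Return $F$\;
\end{algorithm}

\subsection*{Running time}
\begin{lemma}\label{time}
Algorithm~\ref{alg} has $O(\lambda^8)$ rounds. Each round makes $O(\lambda^2)$ flow calls, and otherwise uses $\tilde O(m)$ work and polylogarithmic depth.
\end{lemma}
\begin{proof}
By Lemmas~\ref{modify} and~\ref{plan}, a completed round multiplies $f-1$ by at most $1-\Omega(\lambda^{-7})$. This bounds the number of rounds.

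We use standard deterministic routines for sorting, spanning forests, Euler tours, lowest common ancestors and pointer jumping~\cite{JaJa}, and for maximal independent sets~\cite{GS}. All have near-linear work and polylogarithmic depth. Shortest paths to a target set in a digraph take one flow call. To see this, send a unit from every vertex, give each arc cost one, and let each vertex bypass the digraph at cost $n$. Choosing one flow-carrying arc out of each vertex gives a shortest path forest.

Each vertex lies in at most $\lambda$ of the sets $\widehat Q(u)$, and likewise for $\hR(u)$. Each region touches these sets for at most $\lambda$ isolated branches. Hence all our networks have $O(n)$ nodes and $O(m\lambda)$ arcs, and they can be built by sorting. No arc needs capacity above a polynomial in $n$. The remaining details are as follows.
\begin{enumerate}[(1)]
\item \emph{Marking.} Step (1) of a phase treats all branches of one level with one flow call. Step (2) takes $\lambda$ stages, each of which extracts at most one path from a spanning tree of each region. Step (3) makes $2\lambda$ flow calls. Afterwards the sets $R(u)$ and the stamps take one call per level.

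\item \emph{Finding the plan.} The search flow is acyclic and its routes have total length $O(n)$. We obtain them by pairing entering and leaving units at each node. In Lemma~\ref{descent} the next step depends only on the current vertex, so all extensions are paths in one forest. Their total length is $O(n\lambda)$, and pointer jumping lists them. The conflict graph has $O(n\lambda^2)$ edges.

\item \emph{Modification.} The used bodies are disjoint. To find all the edges $e(w)$ of Lemma~\ref{free}, each candidate edge offers its larger stamp to the interior of its tree path. Cover that interior by at most four vertical paths whose numbers of vertices are powers of two. Then pass minima from each such path to its two halves, in $\lambda$ stages. One reachability computation finds all vertices that must be freed, and their exchanges are made simultaneously. The added paths have disjoint interiors and are read off from the marked trees and the spanning trees of the regions. The final pruning uses Euler tours.\qedhere
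\end{enumerate}
\end{proof}

\subsection*{Approximation guarantee}
The forest is valid at all times, so it only remains to justify the answer ``infeasible''.

\begin{lemma}\label{value}
If some Steiner tree $T^*$ has degree at most $b(v)$ at every vertex $v$, then $N\ge f-1$.
\end{lemma}
\begin{proof}
We may assume that the leaves of $T^*$ are terminals. Root it at a leaf $r^*$. Then every vertex $v$ has at most $b(v)-1$ children in $T^*$.

Consider a cut of finite capacity $\kappa$ in the search network, with each branch node split into an arc of capacity one. Let $S\subseteq\hV$ be the set of vertices on the source side, and put $\beta=\sum_{z\in S}(b(z)-1)$. Let $J$ consist of the roots and the light children of vertices in $S$. A vertex $z$ of $F$ has at least $\deg(z)-2$ light children, so
\begin{equation}\label{count}
|J|+\sum_{z\in S}\room(z)\ge f+\beta.
\end{equation}

Let $W$ be the set of branches $v$ with $\hR(v)\cap S\ne\emptyset$, and let $\kappa_1$ be the number of branches in $J$ whose arc is cut. Then
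\[
\kappa\ge\kappa_1+K|W|+\sum_{z\in S}\room(z).
\]
For a branch of $J$ whose arc is not cut, all moves end in $S$. If such a branch is not isolated, its partner is therefore in $W$. Let $J_0$ be the set of isolated branches in $J\setminus W$ whose arc is not cut. Then $|J|\le\kappa_1+(\lambda+1)|W|+|J_0|$. Since $K\ge\lambda+1$, inequality \eqref{count} gives
\[
\kappa\ge f+\beta-|J_0|.
\]
We finish by showing that $|J_0|\le\beta+1$.

If $u'<u$ are both in $J_0$, then $p(u')\in S$ and $u\notin W$, so $u'$ is open in $u$. Thus (S) applies to any two branches of $J_0$. In particular, at most one of their cores contains $r^*$.

For every other $u\in J_0$, follow $T^*$ from the terminal $\ell(u)\in C(u)$ to $r^*$. Let $x$ be the last vertex of this path in $\hC(u)$, and let $z$ be its next vertex in $\hV$. The set $R(u)\setminus C(u)$ is covered by the sets $R(u')$ with $u'$ open in $u$. By Lemma~\ref{marking}(iv), none of these is linked to $C(u)$. So $z\notin\hR(u)$. The subpath from $x$ to $z$ is therefore a move of $u$, and $z\in S$.

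The vertex just before $z$ is a child of $z$ in $T^*$. It lies in $\hC(u)$ or in a region touching $C(u)$, so by (S) different branches give different children. The vertices of $S$ have at most $\beta$ children in total. Hence $|J_0|\le\beta+1$ and $\kappa\ge f-1$.
\end{proof}

We can now prove the three theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{modify}, a returned forest is a Steiner tree with degrees at most $b(v)+1$. By Lemma~\ref{value}, the answer ``infeasible'' is correct. Lemma~\ref{time} gives the resource bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fast}]
If $|Z|=2$, any path between the terminals will do. Otherwise $\opt\ge2$. With a uniform bound $b$, the algorithm succeeds whenever $b\ge\opt$. Binary search finds a successful $b$ such that $b=2$ or the bound $b-1$ fails. Then $b\le\opt$, and the tree has degree at most $\opt+1$. A flow call takes $m^{1+o(1)}$ time deterministically~\cite{BCP}, and $\tilde O(m+n^{1.5})$ time with high probability~\cite{BLL}.
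\end{proof}

\begin{proof}[Proof of Theorem~\ref{parallel}]
We use the same binary search. A flow call reduces to minimum weight bipartite perfect matching in the standard way~\cite{KUW}. Try every flow value $q$ in parallel, split the arcs into unit arcs, and add $q$ unit arcs of cost zero from $t$ to $s$. Make a left and a right copy of every unit arc. Join the left copy of $e$ to the right copy of $e'$, at the cost of $e$, if $e'$ starts where $e$ ends. Join the two copies of $e$ at cost zero, unless $e$ is an added arc. Perfect matchings then correspond to circulations that use all added arcs. The weights are polynomially bounded, so an optimal matching can be found in RNC~\cite{MVV}.

The weights can be removed by a deterministic NC reduction. By~\cite{KLST}, the maximum weight of a matching in a bipartite graph with positive integer weights $w$ equals the maximum size of a matching in the graph with edges $u_iv_j$, for every edge $uv$ and all $i,j\ge1$ with $i+j=w(uv)+1$. That size can be found by parallel perfect matching queries with dummy vertices. Subtracting our costs from a large common value, we can thus compute the minimum cost of a perfect matching, also with any one edge forced. Keep the edges that lie in some optimal perfect matching. They are all tight for an optimal dual solution, so any perfect matching among them is optimal.

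For the converse, take a bipartite graph with sides $A,B$ of size $k$ and no isolated vertex. Replace each vertex of $A$ by $3k$ copies with the same neighbours, and add a path through $B$. If the original graph has a perfect matching, the new graph has a spanning tree of degree at most $3k+2$. So the approximation returns one of degree at most $3k+3$. Choose one tree edge at each copy, and identify the copies again. This gives a bipartite multigraph on $A\cup B$ with $3k^2$ edges and maximum degree at most $3k+3$. Its edges can be coloured properly with $3k+3$ colours in NC~\cite{LPV}. The largest colour class has at least $k^2/(k+1)>k-1$ edges, so it is a perfect matching.
\end{proof}

\end{document}
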